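\documentclass[a4paper,oneside,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\K}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Kb}{\mathrm{K}^b(\operatorname{proj}\Lambda)}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\ps}{\langle\!\langle\xi\rangle\!\rangle}
\newcommand{\PMP}{\mathbf{P}^\bullet_{(M,P)}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\udim}{\operatorname{\underline{dim}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
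\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Non-existence of phantoms]{Non-existence of phantoms for Nakayama algebras and anticanonical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{16E35, 16G20, 16E45, 14F08}

\begin{document}

\begin{abstract}
In $\tau$-tilting theory one can tell whether a rigid object generates the derived category by counting its summands. Rundsveen and Vaso showed that this remains true for $\tau_d$-rigid pairs over certain truncated linear Nakayama algebras. For general complexes such statements fail because of phantoms, that is, nonzero admissible subcategories with zero Grothendieck group. We prove that the derived category of a Nakayama algebra of finite global dimension has no phantoms, so that every exceptional sequence of maximal length is full. The same holds for string algebras and for endomorphism algebras of modules over Nakayama algebras, provided the global dimension is finite. It also holds for rational surfaces with an anticanonical cycle, and in particular for all smooth projective toric surfaces. The proof deforms a putative phantom over a free algebra. Finally, we extend the counting criterion for $\tau_d$-rigid pairs to all Nakayama algebras.
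\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical background and motivation}
The definition of a tilting object has two parts: some extension groups vanish, and the object generates. The second part is much harder to check, and one would like to replace it by a count of indecomposable summands. We recall what is known about this.

\subsubsection*{Counting summands.}
Let $\Lambda$ be a finite-dimensional algebra. A rigid module $T$ of projective dimension at most one is tilting as soon as $|T|=|\Lambda|$ \cite{Bo}, and a $2$-term presilting complex with $|\Lambda|$ summands is silting \cite{AIR}. There are similar criteria for partial tilting modules over representation-finite algebras \cite{RS}, for exceptional sequences over path algebras \cite{CB}, and for presilting complexes over silting-discrete \cite{AM} and gentle algebras \cite{APS}.

\subsubsection*{$\tau_d$-tilting theory.}
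In higher Auslander--Reiten theory \cite{Iy}, the role of $2$-term presilting complexes is taken by the $(d+1)$-term complexes $\PMP$ attached to $\tau_d$-rigid pairs $(M,P)$ \cite{JJ,MM}. Pairs that come from functorially finite $d$-torsion classes give silting complexes \cite{AHJKPT}. Rundsveen and Vaso \cite{RV} studied the truncated linear Nakayama algebras $\Lambda(n,l)$ that admit a $d$-cluster tilting module. They classified the $\tau_d$-rigid pairs with $n$ summands and deduced, case by case, that all of them give silting complexes. They asked how far the number of summands controls maximality in general, and observed that most $\Lambda(n,l)$ are not silting-discrete.

\subsubsection*{Phantoms.}
A \emph{phantom} is a nonzero admissible subcategory with zero Grothendieck group. Kuznetsov conjectured that if a category has a full exceptional sequence of length $n$, then all its exceptional sequences of length $n$ are full \cite{Ku14}. Krah disproved this by finding a phantom on the blow-up of $\mathbb{P}^2$ in ten general points \cite{Kr}. This leads to an algebra $\Lambda$ with a presilting complex that has $|\Lambda|$ summands and is not silting \cite{Ka}, and to partial tilting modules with the same defect \cite{CT}.

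There are few results in the other direction. Exceptional sequences of maximal length are full on del Pezzo surfaces \cite{KO} and on the second Hirzebruch surface \cite{IOU}. There are no phantoms on del Pezzo surfaces \cite{Pi}, nor on blow-ups of $\mathbb{P}^2$ in very general points of a smooth cubic \cite{BoK}.

\subsubsection*{Motivation.}
We will see that the summands of the complexes in \cite{RV} form exceptional sequences. The silting theorem of \cite{RV} therefore says that certain candidates for phantoms are zero. This raises the question whether a Nakayama algebra can have a phantom at all. Nakayama algebras are rarely piecewise hereditary \cite{HS} and in general their derived categories are wild, so one cannot hope to answer it by listing objects.

\subsection{This paper}
We answer this question in the negative, by an argument that needs no classification of objects.

\subsubsection*{Algebras without phantoms.}
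We call $\Lambda$ an \emph{interval algebra} if there is a basic module $M$ over a Nakayama algebra $\Gamma$ such that $\Lambda$ is a subalgebra of $\End_\Gamma(M)$ containing its radical. Examples are Nakayama algebras, their Auslander algebras, string algebras, and the algebras of commutative grids; see Example \ref{ex:interval}.

\begin{theoremIntro}[Theorem \ref{thm:algebras}]\label{A}
Let $\Lambda$ be an interval algebra of finite global dimension, for example any linear Nakayama algebra.
\begin{enumerate}[(a)]
\item The category $\Kb$ contains no phantom.
\item Every exceptional sequence of length $|\Lambda|$ in $\Kb$ is full.
\item A presilting complex $T$ is silting if and only if $|T|=|\Lambda|$ and $\thick(T)$ is admissible.
\item A complex $T\in\Kb$ with $\Hom(T,T[i])=0$ for all $i\neq0$ is tilting if and only if $|T|=|\Lambda|$ and $\End(T)$ has finite global dimension.
\end{enumerate}
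\end{theoremIntro}

As far as we know, parts (a) and (b) are new already for the algebras $\Lambda(n,l)$.

\subsubsection*{Surfaces without phantoms.}
The same argument applies in geometry.

\begin{theoremIntro}[Theorem \ref{thm:surfaces}]\label{B}
Let $X$ be a smooth projective rational surface over an algebraically closed field. Assume that some anticanonical divisor of $X$ is a cycle of rational curves. Then $\Db(\operatorname{coh}X)$ contains no phantom, and every exceptional sequence of length $\operatorname{rank}K_0(X)$ is full.
\end{theoremIntro}

This covers every smooth projective toric surface, and the blow-up of $\mathbb{P}^2$ in any finite set of smooth points of a nodal cubic. No genericity is required.

\subsubsection*{$\tau_d$-rigid pairs.}
Our last result extends the numerical part of \cite[Theorem A]{RV}, and \cite[Theorem C]{RV}, to all Nakayama algebras.

\begin{theoremIntro}[Theorem \ref{thm:taud}]\label{C}
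Let $\Lambda$ be a linear or cyclic Nakayama algebra, $M$ a module and $P$ a projective module. Assume that $\PMP$ is presilting, as it is for every $\tau_d$-rigid pair in a $d$-cluster tilting subcategory. Then $|M|+|P|\le|\Lambda|$, with equality if and only if $\PMP$ is silting.
\end{theoremIntro}

The linear case follows quickly from Theorem \ref{A}. The cyclic case, where the global dimension may be infinite, has a separate proof.

\subsubsection*{The method and its sources.}
We restrict a putative phantom to a ``boundary'', which is a trivalent graph with a short exact sequence at each vertex. We then reglue the boundary along each edge, using noncommuting parameters. The obstructions to lifting this deformation lie in the dual of $\HH_0$, so they vanish for a phantom. However, a phantom has objects that cannot move under the lifted deformation, while every nonzero object on the boundary does move.

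Several ingredients have a history. The idea of restricting an admissible subcategory to an anticanonical curve is taken from \cite{Pi}; see also \cite{BoK}. Our boundaries are elementary versions of functors to topological Fukaya categories \cite{DK,HKK}, and the boundary we use for surfaces is modelled on \cite{STZ}. The condition we impose on them is a weak form of a noncommutative anticanonical divisor \cite{Se}, or relative Calabi--Yau structure \cite{BD}. No theorems from these papers are needed.

\subsection{Structure}
Section \ref{sec:prelim} fixes notation and recalls standard facts. Section \ref{sec:boundary} contains the deformation argument. It is applied to algebras in Section \ref{sec:algebras} and to surfaces in Section \ref{sec:surfaces}, and either of these can be read without the other. Section \ref{sec:taud} treats $\tau_d$-rigid pairs. Section \ref{sec:summary} describes what remains open.

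\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
We work over a field $\K$ and write $D=\Hom_\K(-,\K)$. Algebras other than dg algebras are finite-dimensional, and modules are finitely generated right modules unless we say otherwise. The number of nonisomorphic indecomposable summands of $T$ is $|T|$. Complexes are cohomologically graded with differential $\partial$, and $\fib(\phi)=\cone(\phi)[-1]$.

A complex $T\in\Kb$ is \emph{presilting} if $\Hom(T,T[i])=0$ for $i>0$. It is \emph{silting} if moreover $\thick(T)=\Kb$. If $T$ is presilting, then $K_0(\thick(T))\cong\ZZ^{|T|}$ by \cite[Theorem 2.27]{AI}. A sequence $(E_1,\dots,E_r)$ is \emph{exceptional} if $\RHom(E_i,E_i)=\K$ for all $i$ and $\RHom(E_j,E_i)=0$ for $j>i$. It is \emph{full} if it generates the ambient category.

\subsection{Admissible subcategories}
In this subsection $\cT$ is either $\Kb$ for a bound quiver algebra $\Lambda$ of finite global dimension, or $\Db(\operatorname{coh}X)$ for a smooth projective rational surface $X$ over an algebraically closed field. In the second case $\cT$ has a full exceptional sequence \cite{Or}. In both cases $K_0(\cT)$ is free of finite rank.

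A thick subcategory $\cP\subseteq\cT$ is \emph{admissible} if its inclusion has both adjoints. Then its right orthogonal $\cP^\perp$ is admissible too, and every exceptional sequence generates an admissible subcategory \cite{BK}. A projection of a generator of $\cT$ generates $\cP$. The Hochschild homology $\HH_*(\cP)$ is that of the dg endomorphism algebra of any generator of $\cP$. The inclusions induce isomorphisms \cite{Ke,Ku09}
\begin{equation}\label{eq:additive}
K_0(\cP)\oplus K_0(\cP^\perp)\cong K_0(\cT),\qquad \HH_0(\cP)\oplus\HH_0(\cP^\perp)\cong\HH_0(\cT).
\end{equation}

\begin{lemma}\label{lem:HH}
If $\cP\subseteq\cT$ is admissible and $K_0(\cP)=0$, then $\HH_0(\cP)=0$.
\end{lemma}

\begin{proof}
The image of the Chern character $K_0(\cT)\to\HH_0(\cT)$ spans $\HH_0(\cT)$. For algebras this is Lenzing's theorem that $\rad\Lambda\subseteq[\Lambda,\Lambda]$ when the global dimension is finite \cite{Le}. For surfaces it follows from \eqref{eq:additive}, applied to a full exceptional sequence. Since $K_0(\cP^\perp)\to K_0(\cT)$ is surjective, so is $\HH_0(\cP^\perp)\to\HH_0(\cT)$. Now use \eqref{eq:additive}.
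\end{proof}

\subsection{Nakayama algebras and interval algebras}\label{subsec:nakayama}
A \emph{Nakayama algebra} is a bound quiver algebra whose quiver is a disjoint union of oriented lines and oriented cycles. It is \emph{linear} if there are no cycles.

Let $\Gamma$ be a connected Nakayama algebra with $n$ vertices. Label the vertices by $\ZZ/n$ so that $\rad P(a)$ is zero or has top $S(a+1)$. For $a\in\ZZ$ let $f(a)$ be $a$ plus the length of $P(a)$. Then $f$ is nondecreasing. We use the covering $\tilde\Gamma$ of $\Gamma$ with vertex set $\ZZ$ \cite{BG}. If $\Gamma$ is linear, then $\tilde\Gamma$ is a disjoint union of copies of $\Gamma$.

The indecomposable $\tilde\Gamma$-modules are the \emph{intervals} $[a,b)$ with $a<b\le f(a)$. The composition factors of $[a,b)$ are $S(a),\dots,S(b-1)$, read from the top. Thus $P(a)=[a,f(a))$ and $\Omega[a,b)=[b,f(a))$. We have
\begin{equation}\label{eq:hom}
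\Hom([a,b),[a',b'))\neq0\iff a'\le a<b'\le b.
\end{equation}
In that case the space is spanned by the map which is the identity on the common part. The indecomposable $\Gamma$-modules are the intervals up to translation by $n\ZZ$. Morphism spaces over $\Gamma$ are direct sums, over all translates, of morphism spaces over $\tilde\Gamma$. The same is true for $\RHom$ from a bounded complex of projective $\tilde\Gamma$-modules.

\begin{definition}
An \emph{interval algebra} is a unital subalgebra $\Lambda\subseteq E=\End_\Gamma(M)$ with $\rad E\subseteq\Lambda$, where $\Gamma$ is a Nakayama algebra and $M$ is a basic $\Gamma$-module.
\end{definition}

Since $E/\rad E$ is a product of copies of $\K$, such a subalgebra is given by a partition of the set of indecomposable summands of $M$. It is spanned by $\rad E$ and one idempotent for each class of the partition.

\begin{example}\label{ex:interval}
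\begin{enumerate}[(a)]
\item Nakayama algebras are interval algebras. So are their Auslander algebras and the endomorphism algebras of their basic $d$-cluster tilting modules.
\item Let $\Gamma$ be linear and hereditary, and let all summands of $M$ have a common composition factor. By \eqref{eq:hom} we obtain in this way the incidence algebra of any finite subposet of $\ZZ^2$.
\item Let $\Lambda=\K Q/I$ be monomial. Assume that for each arrow $\alpha$ there is at most one arrow $\beta$ with $\alpha\beta\notin I$, and at most one arrow $\beta$ with $\beta\alpha\notin I$. Joining $\alpha$ to $\beta$ whenever $\alpha\beta\notin I$ arranges the arrows in lines and cycles. This gives a Nakayama algebra containing $\Lambda$ and having the same radical; compare \cite{EHIS}. Hence string algebras and radical square zero bound quiver algebras are interval algebras.
\end{enumerate}
\end{example}

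\section{Anticanonical boundaries}\label{sec:boundary}

\subsubsection*{Aim.}
We define boundaries of dg categories and prove Theorem \ref{thm:vanishing}, which says that a phantom restricts to zero on an anticanonical boundary.

\subsubsection*{Strategy.}
We introduce a variable $\xi_e$ for each edge $e$ of the boundary and change the gluing along $e$ by the factor $1+\xi_e$. Lemma \ref{lem:lift} lifts this deformation to the phantom. On the objects that corepresent the edges, the lifted deformation turns out to be trivial. Lemma \ref{lem:walk} shows that this is possible only if these objects are zero.

\subsection{Boundaries}
Let $\cA$ be a pretriangulated dg category with finite direct sums.

\begin{definition}
A \emph{boundary} of $\cA$ consists of
\begin{enumerate}[(a)]
\item a finite quiver $G=(G_0,G_1,s,t)$ without loops, in which every vertex is incident with exactly three arrows;
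\item for each arrow $e$, a dg functor $N_e$ from $\cA$ to complexes of vector spaces with finite-dimensional total cohomology;
\item for each vertex $v$, a short exact sequence $N_v$ of dg functors whose three terms are, in some order, the $N_e$ with $e$ incident with $v$.
\end{enumerate}
\end{definition}

Fix a boundary and an object $Y\in\cA$. Consider the dg algebras
\[
B=\cA(Y,Y),\qquad B_0=\prod_{v\in G_0}\End_\K(N_v(Y)),\qquad B_1=\prod_{e\in G_1}\End_\K(N_e(Y)).
\]
Here an endomorphism of a short exact sequence is a graded linear endomorphism of its middle term that preserves the first term. It induces endomorphisms of all three terms. We obtain two dg algebra maps $s,t\colon B_0\to B_1$, where $s(a)_e$ is induced by $a_{s(e)}$ and $t(a)_e$ is induced by $a_{t(e)}$.

Let $\bar B=B_0\oplus\eta B_1$ be their homotopy equalizer. The symbol $\eta$ has degree $1$, and
\begin{align*}
(a+\eta b)(a'+\eta b')&=aa'+\eta\bigl((-1)^{\deg a}s(a)b'+b\,t(a')\bigr),\\
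\partial(a+\eta b)&=\partial a+\eta\bigl(t(a)-s(a)-\partial b\bigr).
\end{align*}
This is a dg algebra with underlying complex $\fib(t-s)$. The action of $B$ gives a map $\rho\colon B\to B_0$ with $s\rho=t\rho$, and hence a dg algebra map $\rho\colon B\to\bar B$.

\begin{definition}
The boundary is \emph{anticanonical} if, for every $Y\in\cA$, there is an isomorphism $\cone(\rho)\cong(DB)[-1]$ in the derived category of dg $B$-bimodules.
\end{definition}

\subsection{Noncommutative power series}
Let $\xi_e$, for $e\in G_1$, be noncommuting variables of degree zero. For a vector space $V$, let $V\ps$ be the space of all formal sums $\sum_w v_ww$, where $w$ runs through the words in these variables and $v_w\in V$. We apply this degreewise to complexes and dg algebras. The variables commute with the coefficients.

Our first lemma is the usual obstruction argument; compare \cite{GM,ELO}.

\begin{lemma}\label{lem:lift}
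Let $\rho\colon R\to\bar R$ be a map of dg algebras with $H^1(\cone(\rho))=0$. Let $\gamma\in\bar R^1\ps$ have constant term $0$ and satisfy $\partial\gamma+\gamma^2=0$. Then there are $\mu\in R^1\ps$ with constant term $0$ and $\Phi\in\bar R^0\ps$ with constant term $1$ such that
\begin{equation}\label{eq:MC}
\partial\mu+\mu^2=0\qquad\text{and}\qquad\partial\Phi+\gamma\Phi-\Phi\rho(\mu)=0.
\end{equation}
\end{lemma}

\begin{proof}
For any $\mu$ and $\Phi$ with the given constant terms, denote the left-hand sides in \eqref{eq:MC} by $o$ and $o'$. The Leibniz rule gives
\[
\partial o=o\mu-\mu o,\qquad\partial o'=-\gamma o'-o'\rho(\mu)-\Phi\rho(o).
\]
Assume that $o$ and $o'$ involve only words of length at least $r$. For $r=1$ this holds with $\mu=0$ and $\Phi=1$. For a word $w$ of length $r$ we get $\partial o_w=0$ and $\partial o'_w=-\rho(o_w)$. So $(o_w,o'_w)$ is a $1$-cocycle of $\cone(\rho)$. By assumption there are $a_w\in R^1$ and $b_w\in\bar R^0$ with $o_w=-\partial a_w$ and $o'_w=\rho(a_w)+\partial b_w$. Replace $\mu$ by $\mu+\sum a_ww$ and $\Phi$ by $\Phi-\sum b_ww$. Now $o$ and $o'$ involve only words of length at least $r+1$. The claim follows by induction on $r$.
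\end{proof}

The second lemma is the reason for using variables that do not commute.

\begin{lemma}\label{lem:walk}
Let $H_e$, for $e\in G_1$, be finite-dimensional vector spaces. Assume that for each vertex $v$ we are given
\begin{enumerate}[(a)]
\item a cyclic exact sequence $H_e\to H_{e'}\to H_{e''}\to H_e$, where $e,e',e''$ are the arrows at $v$, and
\item for each arrow $e$ at $v$, a series $\varphi_{v,e}\in\End_\K(H_e)\ps$ with constant term $1$, such that the three series at $v$ commute with the maps in (a).
\end{enumerate}
If $\varphi_{s(e),e}=(1+\xi_e)\varphi_{t(e),e}$ for every arrow $e$, then $H_e=0$ for every arrow $e$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the category of pairs $(H,\varphi)$, where $H$ is a finite-dimensional vector space and $\varphi\in\End_\K(H)\ps$ has constant term $1$. Morphisms are the linear maps that commute with all coefficients. This is an abelian category whose objects have finite length. The group of series $g\in\K\ps$ with constant term $1$ acts on $\mathcal M$ by the automorphisms $(H,\varphi)\mapsto(H,g\varphi)$.

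We claim that the action is free on isomorphism classes of nonzero objects. Let $U\subseteq\K\ps$ be the span of the matrix entries of $\varphi$ in some basis of $H\neq0$. It is nonzero, finite-dimensional, and depends only on the isomorphism class of $(H,\varphi)$. So if $(H,g\varphi)\cong(H,\varphi)$, then $(g-1)U\subseteq U$. If $g\neq1$, then multiplication by $g-1$ is injective and strictly raises the order of a series. This contradicts $\dim U<\infty$, and the claim follows.

Suppose that $H_{e_0}\neq0$. Choose an end $v_0$ of $e_0$ and a composition factor $\sigma_0$ of $(H_{e_0},\varphi_{v_0,e_0})$. Let $v_1$ be the other end of $e_0$. For the appropriate sign, $\sigma_1=(1+\xi_{e_0})^{\pm1}\sigma_0$ is a composition factor of $(H_{e_0},\varphi_{v_1,e_0})$. The sequence at $v_1$ is exact in $\mathcal M$. Hence $\sigma_1$ is also a composition factor of $(H_{e_1},\varphi_{v_1,e_1})$ for some arrow $e_1\neq e_0$ at $v_1$. Continuing, we find arrows $e_0,e_1,\dots$ and simple objects $\sigma_0,\sigma_1,\dots$ with
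\[
e_{m+1}\neq e_m,\qquad\sigma_{m+1}=(1+\xi_{e_m})^{\pm1}\sigma_m.
\]

Only finitely many isomorphism classes of composition factors occur. So $\sigma_i\cong\sigma_j$ for some $i<j$, and freeness gives
\[
(1+\xi_{e_{j-1}})^{\pm1}\cdots(1+\xi_{e_i})^{\pm1}=1.
\]
The word $\xi_{e_{j-1}}\cdots\xi_{e_i}$ has no two equal adjacent letters. It can therefore arise on the left only by taking exactly one letter from each factor. Its coefficient is then $\pm1$, which is a contradiction.
\end{proof}

\subsection{Vanishing on the boundary}

\begin{theorem}\label{thm:vanishing}
Let $\cA$ have an anticanonical boundary. Let $\cP=\thick(Z)\subseteq H^0(\cA)$ for some object $Z$. Assume that
\begin{enumerate}[(a)]
\item $\HH_0(\cP)=0$, and
\item for every arrow $e$, the functor $H^0N_e$ on $\cP$ is corepresented by an object $Y_e\in\cP$.
\end{enumerate}
Then $N_e(Y)$ is acyclic for all $Y\in\cP$ and all arrows $e$.
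\end{theorem}

\begin{proof}
Put $Y'=\bigoplus_eY_e$ and $Y=Z\oplus Y'$, and form $\rho\colon B\to\bar B$ for this $Y$. Since $Y$ generates $\cP$, we have $\HH_0(B)=0$. Let $\varepsilon_e\in B$ be the projection onto $Y_e$ and put $\varepsilon=\sum_e\varepsilon_e$. By (b), applied to all shifts of $Y$, there is a cocycle $u_e\in N_e(Y_e)\subseteq N_e(Y)$ of degree $0$ such that
\begin{equation}\label{eq:ev}
B\varepsilon_e=\cA(Y_e,Y)\longrightarrow N_e(Y),\qquad b\mapsto bu_e,
\end{equation}
is a quasi-isomorphism of left dg $B$-modules.

\textbf{Step 1: lifting.}
Let $\gamma_e\in\bar B^1$ be $\eta$ times the identity of $N_e(Y)$, and put $\gamma=\sum_e\gamma_e\xi_e$. We have $\partial\gamma_e=0$ and $\gamma_e\gamma_{e'}=0$. Since $s\rho=t\rho$, each $\gamma_e$ commutes with $\rho(B)$ in the graded sense.

Let $R=C^*(B,B)$ and $\bar R=C^*(B,\bar B)$ be the Hochschild cochain complexes. They are dg algebras under the cup product, and $\rho$ induces a dg algebra map $R\to\bar R$. Its cone is $C^*(B,\cone(\rho))$. As the boundary is anticanonical,
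\[
H^1C^*(B,\cone(\rho))\cong H^0C^*(B,DB)\cong D\HH_0(B)=0.
\]
View $\gamma$ as a Hochschild cochain of length zero. By the previous paragraph it is closed and has square zero in $\bar R\ps$. So Lemma \ref{lem:lift} applies. The projections $R\to B$ and $\bar R\to\bar B$ onto cochains of length zero are dg algebra maps. Applying them, we obtain $\mu\in B^1\ps$ and $\Phi\in\bar B^0\ps$, with constant terms $0$ and $1$, which satisfy \eqref{eq:MC}.

\textbf{Step 2: trivializing.}
For a left dg $B$-module $L$, write $L_\mu$ for the complex $L\ps$ with differential $\partial+\mu$. If $L$ is acyclic, then so is $L_\mu$, by induction on the length of words. Hence \eqref{eq:ev} induces a quasi-isomorphism $(B\varepsilon_e)_\mu\to N_e(Y)_\mu$.

Write $\Phi=a+\eta b$. The $B_0$-component of the second equation in \eqref{eq:MC} is $\partial a=a\rho(\mu)$. So $s(a)_e$ is a chain map from $N_e(Y)_\mu$ to the untwisted complex $N_e(Y)\ps$. It is invertible, because its constant term is $1$. The preimage of $u_e$ is then a cocycle of $N_e(Y)_\mu$ with constant term $u_e$.

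Its class comes from a cocycle $\Psi_e\in(B\varepsilon_e)_\mu$ of degree $0$. The constant term of $\Psi_e$ is cohomologous to $\varepsilon_e$, since \eqref{eq:ev} is a quasi-isomorphism. Thus $\Psi=\sum_e\Psi_e$ satisfies
\[
\partial\Psi=-\mu\Psi,\qquad\Psi\varepsilon=\Psi,
\]
and its constant term is cohomologous to $\varepsilon$.

\textbf{Step 3: comparing.}
Put $\Theta=\rho(\varepsilon)\Phi\rho(\Psi)$. By \eqref{eq:MC},
\[
\partial\Theta=\rho(\varepsilon)\bigl(\Phi\rho(\mu)-\gamma\Phi\bigr)\rho(\Psi)-\rho(\varepsilon)\Phi\rho(\mu\Psi)=-\gamma\Theta.
\]
If we write $\Theta=a'+\eta b'$, this says that
\begin{equation}\label{eq:theta}
\partial a'=0\qquad\text{and}\qquad(1+\xi_e)\,t(a')_e-s(a')_e=\partial b'_e\quad\text{for all }e.
\end{equation}
By the first equation, the coefficients of $a'_v$ are chain endomorphisms of the short exact sequence $N_v(Y')$. Let $H_e$ be the total cohomology of $N_e(Y')$, and let $\varphi_{v,e}$ be the series induced on it by $a'_v$. These series have constant term $1$ and commute with the long exact cohomology sequence of $N_v(Y')$. The second equation in \eqref{eq:theta} gives $\varphi_{s(e),e}=(1+\xi_e)\varphi_{t(e),e}$.

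By Lemma \ref{lem:walk}, every $N_e(Y')$ is acyclic. In particular $\Hom(Y_e,Y_e)\cong H^0N_e(Y_e)=0$, so $Y_e=0$ in $\cP$. Hence $H^0N_e$ vanishes on $\cP$, which is closed under shifts.
\end{proof}

\section{Phantoms for interval algebras}\label{sec:algebras}

\subsubsection*{Aim.}
We construct an anticanonical boundary for an interval algebra $\Lambda\subseteq\End_\Gamma(M)$ and deduce Theorem \ref{A}.

\subsubsection*{Strategy.}
We move a point along the quiver of $\Gamma$ and record which summands of $M$ contain it. This gives a $\Lambda$-module which changes by one simple module whenever an interval begins or ends. The boundary is the circle traced by the point, together with chords that join ends of intervals to beginnings.

\subsection{The chord diagram}
Assume for the moment that $\Gamma$ is connected with $n$ vertices. Let $\mathcal I$ be the set of intervals lying over the indecomposable summands of $M$. The group $n\ZZ$ acts freely on $\mathcal I$. Choose $\delta>0$ with $\delta(b-a)<\frac12$ for all $[a,b)\in\mathcal I$. For $i=[a,b)$ put
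\[
\alpha_i=a+\delta(b-a),\qquad\omega_i=b-\delta(b-a).
\]
These real numbers, which we call \emph{endpoints}, are pairwise distinct. Write $i\to j$ if $\Hom(i,j)\neq0$. By \eqref{eq:hom},
\begin{equation}\label{eq:cross}
i\to j\iff\alpha_j\le\alpha_i<\omega_j\le\omega_i.
\end{equation}
The algebra $\End_\Gamma(M)$ has a basis of canonical maps $\theta_{ji}$, indexed by the $n\ZZ$-orbits of pairs $i\to j$. For $i\to j\to l$, the product $\theta_{lj}\theta_{ji}$ is $\theta_{li}$ if $i\to l$, and zero otherwise.

For a real number $r$ which is not an endpoint, let $W(r)$ be the vector space with basis $\{w_i\mid\alpha_i<r<\omega_i\}$. For any other $i$ we put $w_i=0$. Let $\theta_{ji}$ send $w_{i'}$ to $w_{j'}$ whenever $w_{i'}$ is a basis vector and $(i',j')$ is a translate of $(i,j)$, and let it kill the other basis vectors. This makes $W(r)$ a left module. Indeed, if $i\to j\to l$ and $w_i,w_l\neq0$, then $w_j\neq0$ and $i\to l$ by \eqref{eq:cross}.

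At an endpoint, write $W^-$ and $W^+$ for the modules $W(r)$ just before and just after it. Let $S_i$ be the simple left module belonging to $i$. By \eqref{eq:cross} there are exact sequences
\begin{equation}\label{eq:ses}
\begin{aligned}
&0\to W^-\to W^+\to S_i\to0&&\text{at }\alpha_i,\\
&0\to S_i\to W^-\to W^+\to0&&\text{at }\omega_i.
\end{aligned}
\end{equation}

The endpoints subdivide the circle $\mathbb{R}/n\ZZ$. If $\Gamma$ is not connected, we do all this for each block on which $M$ is nonzero, and obtain several circles. Now choose a permutation $\pi$ of the indecomposable summands of $M$ whose cycles are the classes of the partition defining $\Lambda$. Then $S_i\cong S_{\pi(i)}$ as $\Lambda$-modules, and we identify them. Let $G$ be the quiver whose vertices are the endpoints on the circles, with the following arrows $e$ and left $\Lambda$-modules $W_e$:
\begin{itemize}
\item each arc between consecutive endpoints, oriented by increasing $r$, with $W_e=W(r)$;
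\item for each summand $i$, a \emph{chord} from $\omega_i$ to $\alpha_{\pi(i)}$, with $W_e=S_i$.
\end{itemize}
For a vertex $v$, let $W_v$ be the corresponding sequence in \eqref{eq:ses}.

\begin{proposition}\label{prop:fourterm}
There is an exact sequence of $\Lambda$-bimodules
\[
0\longrightarrow\Lambda\longrightarrow\prod_{v\in G_0}\End_\K(W_v)\xrightarrow{\ t-s\ }\prod_{e\in G_1}\End_\K(W_e)\xrightarrow{\ \mathrm{Tr}\ }D\Lambda\longrightarrow0,
\]
where the first map is the action and $\mathrm{Tr}(\phi)(\lambda)=\sum_e\operatorname{tr}_{W_e}(\phi_e\lambda)$.
\end{proposition}

\begin{proof}
All maps are bimodule maps, and $t-s$ vanishes on $\Lambda$. At each vertex, the arrows carrying the outer terms of $W_v$ are both incoming or both outgoing, and the third arrow has the opposite direction. So $\mathrm{Tr}\circ(t-s)=0$ by additivity of the trace.

Let $E_{ji}$ be the matrix unit that sends $w_i$ to $w_j$. The space $\End_\K(W_v)$ is spanned by the matrix units of the middle term, with the following exceptions. At $v=\alpha_l$ we omit those with $j=l\neq i$, and at $v=\omega_l$ we omit those with $i=l\neq j$. It follows that the two-term complex given by $t-s$ is a direct sum of pieces of two kinds.

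\textbf{Pieces with $i\neq j$.}
There is one piece for each orbit of ordered pairs $(i,j)$ of distinct intervals for which $J=[\alpha_i,\omega_i]\cap[\alpha_j,\omega_j]$ is nonempty. The unit $E_{ji}$ is present on every arc of $J$ and at every interior vertex of $J$. It is present at the left end of $J$ if and only if $\alpha_j<\alpha_i$, and at the right end if and only if $\omega_j<\omega_i$. So the piece is the cellular cochain complex of $J$ relative to the omitted ends. By \eqref{eq:cross} there are three cases.
\begin{itemize}
\item If $i\to j$, no end is omitted. The cokernel is zero, and the kernel is spanned by the action of $\theta_{ji}$.
\item If $j\to i$, both ends are omitted. The kernel is zero, and the cokernel is one-dimensional, spanned by $E_{ji}$ on any one arc.
\item Otherwise exactly one end is omitted, and the piece is acyclic.
\end{itemize}

\textbf{Diagonal pieces.}
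There is one piece for each cycle of $\pi$. It consists of the units $E_{ii}$ with $i$ in this cycle, and of the corresponding chords. The segments $[\alpha_i,\omega_i]$ and the chords join up to an oriented circle, and the piece is the cellular cochain complex of that circle. Its kernel is spanned by the action of the corresponding idempotent of $\Lambda$. Its cokernel is one-dimensional, spanned by $E_{ii}$ on any one arc.

Thus $\Lambda$ maps isomorphically onto the kernel of $t-s$. Moreover, $\operatorname{tr}(E_{ji}\lambda)$ is the coefficient of $w_i$ in $\lambda w_j$. So $\mathrm{Tr}$ sends the basis of the cokernel just described to the dual of the basis of $\Lambda$ formed by the $\theta_{ij}$ with $i\neq j$ and the idempotents.
\end{proof}

\begin{example}
Let $\Lambda$ be the path algebra of type $\mathbb{A}_2$, with $M=[0,2)\oplus[1,2)$. The endpoints satisfy $\alpha_1<\alpha_2<\omega_1<\omega_2$. The four arcs carry $S_1$, the indecomposable module $W$ of length two, $S_2$ and $0$. At both $\alpha_2$ and $\omega_1$ we find the sequence $0\to S_1\to W\to S_2\to0$. The terms in Proposition \ref{prop:fourterm} have dimensions $3$, $8$, $8$ and $3$.
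\end{example}

\subsection{Admissible subcategories of $\Kb$}

\begin{proposition}\label{prop:algboundary}
Let $\cA$ be the dg category of bounded complexes of finitely generated projective $\Lambda$-modules. The functors $N_e=-\otimes_\Lambda W_e$ and the sequences $N_v=-\otimes_\Lambda W_v$ form an anticanonical boundary of $\cA$.
\end{proposition}

\begin{proof}
Let $Y\in\cA$ and $Y^*=\Hom_\Lambda(Y,\Lambda)$. The functor $Y\otimes_\Lambda-\otimes_\Lambda Y^*$ from $\Lambda$-bimodules to dg $B$-bimodules is exact. It sends the four terms in Proposition \ref{prop:fourterm} to $B$, $B_0$, $B_1$ and $DB$. Indeed, by naturality it is enough to note that for idempotents $p,q\in\Lambda$ we have
\[
q\Lambda p=\Hom_\Lambda(p\Lambda,q\Lambda),\quad q\End_\K(W)p=\Hom_\K(pW,qW),\quad q(D\Lambda)p=D\Hom_\Lambda(q\Lambda,p\Lambda),
\]
where $W$ is any $W_e$ or $W_v$. We obtain an exact sequence of dg bimodules
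\[
0\to B\xrightarrow{\rho}B_0\xrightarrow{t-s}B_1\to DB\to0.
\]
Since $\bar B=\fib(t-s)$, this gives $\cone(B\to\bar B)\cong(DB)[-1]$.
\end{proof}

\begin{theorem}\label{thm:algebras}
Let $\Lambda$ be an interval algebra of finite global dimension. Then statements (a)--(d) of Theorem \ref{A} hold.
\end{theorem}

\begin{proof}
(a) Let $\cP$ be admissible with $K_0(\cP)=0$. Then $\HH_0(\cP)=0$ by Lemma \ref{lem:HH}. Each $W_e$ has finite projective dimension, so $H^0N_e$ is corepresented on $\Kb$ by $\RHom_{\Lambda^{\mathrm{op}}}(W_e,\Lambda)$. Applying the left adjoint of the inclusion, we see that it is corepresentable on $\cP$. By Proposition \ref{prop:algboundary} and Theorem \ref{thm:vanishing}, the complex $Y\otimes_\Lambda W_e$ is acyclic for all $Y\in\cP$ and all $e$. Every simple left module occurs on a chord. Hence $Y\otimes_\Lambda(\Lambda/\rad\Lambda)$ is acyclic, and $Y=0$ in $\Kb$.

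(b) and (c) If $\cP$ is admissible and $K_0(\cP)$ has rank $|\Lambda|$, then $K_0(\cP^\perp)=0$ by \eqref{eq:additive}. So $\cP^\perp=0$ by (a), and $\cP=\Kb$. This applies to the subcategory generated by an exceptional sequence of length $|\Lambda|$, and to $\thick(T)$ under the conditions in (c). Conversely, a silting complex has $|\Lambda|$ summands \cite{AI}, and its thick closure is the whole category.

(d) Suppose that $\End(T)$ has finite global dimension. Then $\RHom(T,Y)$ and $\RHom(Y,T)$ are perfect over $\End(T)$ for all $Y\in\Kb$. So $\thick(T)$ is admissible, and (c) applies. Conversely, derived equivalences preserve finiteness of the global dimension and the number of simple modules.
\end{proof}

\section{Phantoms for anticanonical surfaces}\label{sec:surfaces}

\subsubsection*{Aim.}
We prove Theorem \ref{B}. Here the boundary is built from the anticanonical curve, with two vertices for each of its components.

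\subsubsection*{Setting.}
The field $\K$ is algebraically closed and $X$ is a smooth projective rational surface. The divisor $C\in|{-K_X}|$ is a \emph{cycle of rational curves}. This means that $C$ is the nodal curve obtained from copies $C_i$ of $\mathbb{P}^1$, indexed by $i\in\ZZ/m$ with $m\ge1$, by gluing $\infty\in C_i$ to $0\in C_{i+1}$. We call the resulting node $p_i$. Sheaves on $C_i$ are viewed as sheaves on $X$ by push-forward.

\subsection{The boundary}
Fix a finite ordered affine open cover of $X$ and write $\check C$ for the total \v{C}ech complex. Let $\cA$ be the dg category of bounded complexes of vector bundles, with $\cA(Y,Y')=\check C(\mathcal{H}om(Y,Y'))$. Then $H^0(\cA)\simeq\Db(\operatorname{coh}X)$. For a coherent sheaf $W$, the cup product makes $Y\mapsto\check C(Y\otimes W)$ a dg functor, and this construction is exact in $W$.

Let $G$ have vertices $(i,q)$ with $i\in\ZZ/m$ and $q\in\{0,\infty\}$. There are two arrows $(i,0)\to(i,\infty)$, carrying the sheaves $\cO_{C_i}(-1)$ and $\cO_{C_i}$. There is one arrow $(i,\infty)\to(i+1,0)$, carrying $\cO_{p_i}$. The vertex $(i,q)$ carries the sequence
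\[
0\to\cO_{C_i}(-1)\xrightarrow{z_q}\cO_{C_i}\to\cO_q\to0,
\]
where $z_q$ is a linear form vanishing at $q$. If $W_e$ is the sheaf on the arrow $e$, put $N_e(Y)=\check C(Y\otimes W_e)$.

\begin{proposition}\label{prop:geoboundary}
This boundary is anticanonical. Moreover, $\bar B$ is quasi-isomorphic to $\RHom_C(Y|_C,Y|_C)$ for every $Y\in\cA$.
\end{proposition}

\begin{proof}
For $S$ equal to $C$, $C_i$ or $p_i$, put $B_S=\check C(\sEnd(Y)\otimes\cO_S)$. The map $\rho$ factors as $B\to B_C\to\bar B$. We first show that $B_C\to\bar B$ is a quasi-isomorphism.

Let $\bar B_i$ be formed like $\bar B$, but using only the two vertices $(i,q)$ and the two arrows carrying $\cO_{C_i}(-1)$ and $\cO_{C_i}$. The normalization sequence of $C$ and the definition of $\bar B$ give
\[
B_C\simeq\fib\Bigl(\bigoplus_iB_{C_i}\to\bigoplus_iB_{p_i}\Bigr),\qquad
\bar B=\fib\Bigl(\bigoplus_i\bar B_i\to\bigoplus_i\End_\K\check C(Y\otimes\cO_{p_i})\Bigr).
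\]
These descriptions are compatible with the action maps. The map $B_{p_i}\to\End_\K\check C(Y\otimes\cO_{p_i})$ is a quasi-isomorphism, since both sides compute the endomorphisms of the fibre of $Y$ at $p_i$. It remains to consider $B_{C_i}\to\bar B_i$.

Put $V=\check C(Y\otimes\cO_{C_i}(-1))$, $V'=\check C(Y\otimes\cO_{C_i})$ and $K=\End_\K(V)\oplus\End_\K(V')$. Since $z_q\colon V\to V'$ is injective, the map
\[
K\to\Hom_\K(V,V'),\qquad(\phi,\phi')\mapsto\phi'z_q-z_q\phi,
\]
is surjective. Its kernel $K_q$ is $\End_\K(N_{(i,q)}(Y))$. Hence
\[
\bar B_i=\fib(K_0\oplus K_\infty\to K)\simeq\fib\bigl(K\to K/K_0\oplus K/K_\infty\bigr)=\fib\bigl(K\to\Hom_\K(V,V')^{2}\bigr),
\]
compatibly with the maps from $K_0\cap K_\infty$, through which $B_{C_i}$ acts. The last term is the standard complex computing the derived endomorphisms of $V\rightrightarrows V'$ as a complex of representations of the Kronecker quiver. By Beilinson's theorem \cite{Be}, the functor $F\mapsto(\mathrm{R}\Gamma(F(-1))\rightrightarrows\mathrm{R}\Gamma(F))$ is fully faithful on $\Db(\operatorname{coh}\mathbb{P}^1)$. So $B_{C_i}\to\bar B_i$ is a quasi-isomorphism.

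This proves the second assertion. Since $\cO_X(-C)\cong\omega_X$, we obtain isomorphisms
\[
\cone(\rho)\cong\cone(B\to B_C)\cong\check C(\sEnd(Y)\otimes\omega_X)[1]\cong(DB)[-1]
\]
in the derived category of $B$-bimodules. The last one is Serre duality. It respects the bimodule structure, because it is composed of the trace form $\sEnd(Y)\cong\sEnd(Y)^\vee$, which is a bimodule map, and the natural isomorphism $\RHom(-,\omega_X)\cong(D\,\mathrm{R}\Gamma(-))[-2]$.
\end{proof}

\subsection{Admissible subcategories of $\Db(\operatorname{coh}X)$}

\begin{theorem}\label{thm:surfaces}
The category $\Db(\operatorname{coh}X)$ contains no phantom. Every exceptional sequence of length $\operatorname{rank}K_0(X)$ in it is full.
\end{theorem}

\begin{proof}
Let $\cP$ be admissible with $K_0(\cP)=0$. Then $\HH_0(\cP)=0$ by Lemma \ref{lem:HH}. The functor $H^0N_e$ is corepresented by the derived dual of $W_e$, so it is also corepresentable on $\cP$.

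Let $Y\in\cP$. By Theorem \ref{thm:vanishing} all $N_e(Y)$ are acyclic, so the dg algebra $\bar B$ of $Y$ is acyclic. By Proposition \ref{prop:geoboundary} we get $Y|_C=0$, and therefore $Y\otimes\omega_X\cong Y$. Serre duality now shows that there are no nonzero morphisms from $\cP^\perp$ to $\cP$. Thus $\Db(\operatorname{coh}X)=\cP\times\cP^\perp$.

A line bundle is indecomposable and has nonzero restriction to $C$, so it lies in $\cP^\perp$. Line bundles generate $\Db(\operatorname{coh}X)$, and hence $\cP=0$. The second statement follows from \eqref{eq:additive}, as in Theorem \ref{thm:algebras}.
\end{proof}

\section{$\tau_d$-rigid pairs for Nakayama algebras}\label{sec:taud}

\subsubsection*{Aim.}
We prove Theorem \ref{C}. The first step is to order the summands of $\PMP$ into an exceptional sequence over the covering. This reduces the linear case to Theorem \ref{A}. In the cyclic case the sequence is infinite, and we use the graph formed by its intervals.

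\subsubsection*{Setting.}
Let $\Lambda$ be a connected Nakayama algebra with $n$ vertices, and use the notation of Section \ref{subsec:nakayama}. Let $d\ge1$, let $M$ be a module and let $P$ be a projective module. As in \cite{RV}, we put
\[
\PMP=P[d]\oplus\sigma_{\ge-d}\mathbf{P}^\bullet(M),
\]
where the second summand is the part of a minimal projective resolution of $M$ in degrees $-d,\dots,0$. We assume that $\PMP$ is presilting. If $M$ lies in a $d$-cluster tilting subcategory, this is equivalent to $(M,P)$ being a $\tau_d$-rigid pair; see \cite[Theorem 3.4]{MM} and \cite[Section 5.1]{RV}.

The cone of $\sigma_{\ge-d}\mathbf{P}^\bullet(M)\to M$ is $(\Omega^{d+1}M)[d+1]$, and $\PMP$ is concentrated in degrees $-d,\dots,0$. It follows that
\begin{equation}\label{eq:orth}
\Hom(\PMP,M[i])=0\qquad\text{for all }i\neq0.
\end{equation}
In particular $\Hom_\Lambda(P,M)=0$.

\subsection{An exceptional sequence}
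Let $\mathsf X_M$ and $\mathsf X_P$ be the sets of intervals lying over the indecomposable summands of $M$ and of $P$. They are disjoint, and we put $\mathsf X=\mathsf X_M\sqcup\mathsf X_P$. To $x=[x_0,x_1)\in\mathsf X$ we attach a complex $T_x$, a module $K_x$ and an integer $\kappa(x)$.
\begin{itemize}
\item If $x\in\mathsf X_M$, define $x_{j+2}=f(x_j)$ for $j\ge0$. This sequence is nondecreasing. Put $T_x=\sigma_{\ge-d}\mathbf{P}^\bullet(x)$, $K_x=\Omega^{d+1}x$ and $\kappa(x)=x_d$.
\item If $x\in\mathsf X_P$, put $T_x=x$, $K_x=0$ and $\kappa(x)=x_0$.
\end{itemize}
In both cases there is a triangle $K_x[d]\to T_x\to x\to K_x[d+1]$. If $K_x\neq0$, then $K_x=[x_{d+1},x_{d+2})$ and $x_{d+1}>\kappa(x)$. Every nonzero term of $T_x$ is of the form $P(c)$ with $c\le\kappa(x)$. Hence
\begin{equation}\label{eq:far}
\RHom(T_x,[u,v))=0\qquad\text{if }u>\kappa(x).
\end{equation}

We order $\mathsf X$ by $\kappa$. Among the finitely many elements with a given value of $\kappa$, we put the element of $\mathsf X_P$ first, if there is one. We order the others by $x_0+x_1$ and then by $x_0$. Denote this total order by $\prec$.

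\begin{lemma}\label{lem:order}
Let $x,y\in\mathsf X$.
\begin{enumerate}[(a)]
\item If $x\preceq y$, then $\RHom(T_x,K_y)=0$.
\item If $x\prec y$, then $\RHom(T_x,y)=0$. Moreover, $\RHom(T_x,x)=\K$.
\item If $x\prec y$, then $\RHom(T_x,T_y)=0$. Moreover, $\RHom(T_x,T_x)=\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:far}. For (b), suppose that $\RHom(T_x,y)\neq0$. If $y\in\mathsf X_P$, then $\kappa(x)\ge\kappa(y)$ by \eqref{eq:far}, and so $x\succeq y$. If $y\in\mathsf X_M$, then \eqref{eq:orth} gives $x\in\mathsf X_M$ and $\RHom(T_x,y)=\Hom(x,y)$. By \eqref{eq:hom} we have $x_0\ge y_0$ and $x_1\ge y_1$. Hence $x_d\ge y_d$, and again $x\succeq y$. In both cases $\RHom(T_x,x)=\End(x)=\K$. Part (c) follows from (a) and (b).
\end{proof}

\subsection{Generation}

\begin{lemma}\label{lem:chordal}
Let $\cS$ be a set of intervals. Assume that whenever two terms of an exact sequence $0\to[b,c)\to[a,c)\to[a,b)\to0$ lie in $\cS$, so does the third. Let $Y$ be an interval whose dimension vector is an integer combination of dimension vectors of members of $\cS$. Then $Y\in\cS$.
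\end{lemma}

\begin{proof}
Regard an interval $[a,b)$ as an edge joining the integers $a$ and $b$. The assumption on $Y=[u,v)$ means that $u$ and $v$ are joined by a path with edges in $\cS$. We use induction on the length of a shortest such path. If this length is $1$, there is nothing to prove.

Otherwise the path and $Y$ form a cycle. Let $a$ be its smallest vertex, and let $b<c$ be the two neighbours of $a$. If $a\neq u$, then $[a,b),[a,c)\in\cS$. So $[b,c)\in\cS$ and the path can be shortened, which is impossible. Hence $a=u$. Then $b$ and $c$ are joined by a shorter path, so $[b,c)\in\cS$ by induction. One of $[a,b)$ and $[a,c)$ lies in $\cS$, and the other is $Y$. Thus $Y\in\cS$.
\end{proof}

\begin{theorem}\label{thm:taud}
We have $|M|+|P|\le n$, with equality if and only if $\PMP$ is silting.
\end{theorem}

\begin{proof}
The complex $\PMP$ has $|M|+|P|$ nonisomorphic indecomposable summands. So equality holds if it is silting \cite{AI}.

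If $\Lambda$ is linear, then by Lemma \ref{lem:order}(c) these summands, taken in decreasing order, form an exceptional sequence. Its length is at most $n$ by \eqref{eq:additive}, and it is full in the case of equality by Theorem \ref{A}(b). From now on let $\Lambda$ be cyclic.

\textbf{The bound.}
Let $\mathsf F$ be the graph with vertex set $\ZZ$ and edge set $\mathsf X$. Write $\chi(T_x,-)$ for the Euler characteristic of $\RHom(T_x,-)$, which is a linear form on dimension vectors. By Lemma \ref{lem:order}(b) the matrix $(\chi(T_x,y))_{x,y}$ is unitriangular. So the vectors $\udim x$ are linearly independent, and $\mathsf F$ is a forest.

The quotient $\mathsf F/n\ZZ$ has $n$ vertices and $|M|+|P|$ edges. The fundamental group of each of its components embeds in $n\ZZ$. Hence $|M|+|P|\le n$. Assume from now on that equality holds. Then all these groups are nontrivial, so every component of $\mathsf F$ is unbounded above.

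\textbf{Generation.}
Let $Q=P(q)$ be an indecomposable projective $\tilde\Lambda$-module. It is enough to show that $Q$ lies in the thick closure of the complexes $T_x$. Choose $x_*\in\mathsf X$ with $\kappa(x_*)<q$. Choose $x^*\succeq x_*$ such that $\RHom(Q,T_x)=0$ for all $x\succ x^*$.

Start with $L=Q$, and let $x$ run from $x^*$ down to $x_*$. At each step replace $L$ by the fibre of the universal map $L\to D\RHom(L,T_x)\otimes_\K T_x$. By Lemma \ref{lem:order}(c), we end with a bounded complex of projectives $L$ such that
\begin{equation}\label{eq:L}
\RHom(L,T_x)=0\qquad\text{for all }x\succeq x_*.
\end{equation}
It comes with a map $L\to Q$ whose cone lies in the thick closure of the $T_x$. Let $\cS$ be the set of intervals $Y$ with $\RHom(L,Y)=0$. It satisfies the assumption of Lemma \ref{lem:chordal}, and it contains all intervals $[u,v)$ with $u$ large.

We claim the following for $y\in\mathsf X$ and an interval $Y$:
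\begin{equation}\label{eq:claim}
\text{if $z\in\cS$ for all $z\succ y$ and $\RHom(T_z,Y)=0$ for all $z\preceq y$, then $Y\in\cS$.}
\end{equation}
Choose $b>\kappa(y)$ such that $[u,u+1)\in\cS$ for all $u\ge b$. Both ends of $Y$ are joined in $\mathsf F$ to integers $\ge b$. So we can write $\udim Y$ as a finite integer combination
\[
\udim Y=\sum_{z\in\mathsf X}c_z\udim z+\sum_{u\ge b}c'_u\udim[u,u+1).
\]
Suppose that $c_z\neq0$ for some $z\preceq y$, and take the smallest such $z$. Apply $\chi(T_z,-)$. By Lemma \ref{lem:order}(b) and \eqref{eq:far} we obtain $0=c_z$, a contradiction. So only members of $\cS$ occur, and Lemma \ref{lem:chordal} proves \eqref{eq:claim}.

We now show by descending induction that $y\in\cS$ for all $y\succeq x_*$. This holds for $y$ large. If it holds for all $z\succ y$, then $\RHom(L,K_y)=0$ by \eqref{eq:claim} and Lemma \ref{lem:order}(a). Together with \eqref{eq:L} this gives $y\in\cS$.

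Finally, by \eqref{eq:far} we may apply \eqref{eq:claim} with $y=x_*$ and $Y=Q$. So the map $L\to Q$ is zero, and $Q$ is a direct summand of its cone.
\end{proof}

Theorem \ref{C} follows by applying Theorem \ref{thm:taud} to each block.

\section{Summary and concluding remarks}\label{sec:summary}

\subsection{Comparison with the truncated case}
Let $\Lambda$ be any Nakayama algebra with a $d$-cluster tilting subcategory. The pair $(\Lambda,0)$ is $\tau_d$-rigid. So by Theorem \ref{C}, the following are equivalent for a $\tau_d$-rigid pair $(M,P)$: it is summand-maximal in the sense of \cite{RV}; it satisfies $|M|+|P|=|\Lambda|$; the complex $\PMP$ is silting. When $\Lambda$ is linear, Theorem \ref{A} shows that the shape of these complexes is irrelevant, since every exceptional sequence of length $|\Lambda|$ is full. Some assumption on $\Lambda$ is needed for this last statement, by \cite{Kr,Ka}.

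\subsection{What remains open}
We have not removed the admissibility assumption from Theorem \ref{A}(c). In particular, we do not know whether every presilting complex $T$ with $|T|=|\Lambda|$ over a linear Nakayama algebra is silting. Theorem \ref{A} shows that a counterexample cannot come from a phantom. To treat the general case by our method, one would replace the orthogonal complement of $\thick(T)$ by the Verdier quotient. There the spaces $H_e$ may be infinite-dimensional, and the walk in Lemma \ref{lem:walk} need not close up.

Theorem \ref{B} says nothing about surfaces whose only anticanonical curve is smooth or cuspidal.

\end{document}
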